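# A linear growth theorem for twisted moduli spaces of bundles on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A$ be an Azumaya algebra on a curve of genus at least two over a number field. The stable $\mathcal A$-modules of coprime rank and degree and with fixed determinant form a Fano variety of Picard rank one. We prove that a dense open subset of this variety has $O(B^{1+\varepsilon})$ rational points of anticanonical height at most $B$, as conjectured by Batyrev and Manin. There is no restriction on the rank or on the Brauer class of $\mathcal A$.

## 1. Introduction

### 1.1. Overview

Throughout, $k$ is a number field and heights are taken relative to $k$.

Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$, with canonical bundle $K$, and let $\mathcal A$ be an Azumaya algebra on $C$. A *module* is a coherent right $\mathcal A$-module. By Tsen's theorem, modules over $\bar k$ are equivalent to coherent sheaves on $C_{\bar k}$. We fix such an equivalence $E\mapsto E^\natural$, and define the rank, degree, determinant and stability of $E$ through $E^\natural$. For torsion-free modules,
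$$\chi(F,E):=\dim\operatorname{Hom}(F,E)-\dim\operatorname{Ext}^1(F,E)=\operatorname{rk}F\,\operatorname{rk}E\,(\mu(E)-\mu(F)+1-g).$$

Fix a stable module of rank $r\ge2$ and degree prime to $r$. Let $M$ be the moduli space of stable modules with the same rank and determinant [Li]. Over $\bar k$ it is the classical moduli space of vector bundles, so it is a smooth Fano variety of dimension $(r^2-1)(g-1)$ and geometric Picard group $\mathbb Z$ [Ra]. Let $H$ be an anticanonical height on $M$.

The linear growth conjecture of Batyrev and Manin [BM] predicts that, for each $\varepsilon>0$, some dense open subset of $M$ has $O(B^{1+\varepsilon})$ rational points with $H\le B$. We prove this conjecture for $M$. When the Brauer class has the largest possible index, no points need to be removed.

**Theorem 1.1** (Maximal index). *If the generic fibre of $\mathcal A$ has index $r$, then for every $\varepsilon>0$,*
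$$\#\{x\in M(k):H(x)\le B\}\ll_\varepsilon B^{1+\varepsilon}.$$

In general there are accumulating subvarieties. For example, when $\mathcal A=\mathcal O_C$ and $r=2$, the extensions of a line bundle of degree one by $\mathcal O_C$ give a $\mathbb P^{g-1}$ with $\gg B^{g/2}$ points. We call $x\in M(k)$ *admissible* if the corresponding module $E$ satisfies $\chi(F,E/F)\ge0$ for every saturated submodule $F\subset E$ defined over $k$.

**Theorem 1.2.** *The non-admissible points of $M(k)$ lie in a proper closed subset of $M$, and for every $\varepsilon>0$,*
$$\#\{x\in M(k):x\text{ is admissible},\ H(x)\le B\}\ll_\varepsilon B^{1+\varepsilon}.$$

The rank of every module is divisible by the index. Hence all points are admissible in the situation of Theorem 1.1, which therefore follows from Theorem 1.2. We prove only the upper bound, and make no claim about an asymptotic formula.

We know of no published bound with the conjectured exponent for these varieties. The smallest case is $g=r=2$, where $M$ is an intersection of two quadrics in $\mathbb P^5$ [Ne]. Over $\mathbb Q$, dimension growth [Sa] gives $O(B^{3/2+\varepsilon})$ in that case, while the delta method of [LRV] needs ten variables to treat a pair of quadrics unconditionally. Accumulation on the lines of these threefolds is studied in [BL]. General upper bounds for Fano varieties are given in [Ta].

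Several ingredients of the proof have classical models. Lemma 3.5 controls a canonical filtration by means of stability at the generic point. This technique appears in [CH] and [Bo], and for principal bundles in [CGLLZ]. Lemma 4.1 is a uniform form of Harish-Chandra's boundedness of normalized orbital integrals, and its proof uses a Grothendieck–Springer family. Lemma 2.2 is a Crofton-type estimate, in the spirit of [Oe].

### 1.2. An example

We describe the strategy when $\mathcal A$ is generically a division algebra of degree $r$. Fix a torsion-free module $G$ of rank $r$, and twist the modules $E$ parametrized by $M$ so that $N=\deg E-\deg G$ is large. Every nonzero map $s:G\to E$ is injective, so it gives an extension
$$0\to G\xrightarrow{\,s\,}E\to T\to0,$$
where $T$ is a torsion module supported on the divisor $D$ of $\det s$. The extension determines $E$.

Choose $s$ of least height. Minkowski's theorem bounds the height of $D$ by a quantity $Y\le B^{1/2N+O(1/N^2)}$. There are about $Y^N$ such divisors. For each of them, the integral structures on $T$ have total mass at most about $Y^N$, the square root of a discriminant. The minimality of $s$ then limits the number of extension classes for each integral structure to about $B^{1/2}Y^{-N}$. The product of the three quantities is at most about $B$. The losses have the form $Y^{O(1)}B^\varepsilon$, so they disappear as $N\to\infty$.

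Two further issues arise in the proof.

* The map $s$ may become singular modulo a prime, or nearly singular at an infinite place. The integral structure on $T$ is then not flat. Such structures are counted in Lemma 4.2.
* If the index is smaller than $r$, a shortest map need not be injective. We assemble $s$ from successive minima, and the gaps between them cost an extra factor. Admissibility gives a saving of exactly the same size (Lemma 3.5).

Section 2 collects facts on adelic vector spaces. Section 3 deduces Theorem 1.2 from a weighted count of extensions, Lemma 3.3, which is proved in Section 4.

## 2. Preparation on adelic vector spaces

Let $\mathbb A$ be the adele ring of $k$. The absolute values $|\cdot|_v$ are normalized as moduli of Haar measure and extended to finite extensions of $k_v$. For finite $v$, let $q_v$ be the size of the residue field. A *constant* is a family $(C_v)$ of positive numbers, almost all equal to $1$. A family of vectors is *bounded* if their norms are at most such a constant, independent of the points being counted.

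An *adelic vector space* is a finite-dimensional $k$-space $W$ with a norm on each $W\otimes k_v$, given by one lattice at almost all places. We write $\operatorname{vol}(W)$ for the Tamagawa volume of the unit ball and $\theta(W)$ for the number of points of $W$ in it. The height of $w\ne0$ is $H(w)=\prod_v\|w\|_v$. We use the following standard facts [BV, GS], in which the implied constants depend on $k$ and the dimensions.

1. $\theta(W)\asymp\operatorname{vol}(W)\,\theta(W^\vee)$.
2. Changing the norms by a constant changes $\theta(W)$ by a bounded factor. If $W\to W''$ is bounded and has kernel $W'$, then $\theta(W)\ll\theta(W')\theta(W'')$.
3. $W$ has a basis $(w_i)$ with $\prod_iH(w_i)\ll\operatorname{vol}(W)^{-1}$.

Let $X$ be a quasi-projective $k$-scheme and $\Omega\subset X(\mathbb A)$ a compact set. We give each vector bundle on $X$ continuous norms that come from an integral model at almost all places. Any two choices agree over $\Omega$ up to a constant. If $X$ is projective, then
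$$\log\operatorname{vol}(\mathcal V_x)=\log H_{\det\mathcal V}(x)+O(1)\qquad(x\in X(k)).\tag{2.1}$$

The kernel of a map of vector bundles is a linear scheme over $X$, and its fibres inherit norms.

**Lemma 2.1.** *A morphism of such linear schemes is bounded over $\Omega$. If it is injective on every geometric fibre, it preserves norms up to a constant.*

*Proof.* The morphism is dual to a map of coherent sheaves, which is surjective in the second case. Locally on $X$, the linear coordinates of the target are linear combinations of those of the source, with regular coefficients. In the second case the converse also holds. These coefficients are bounded on compact sets. ∎

An object described by boundedly many elements of $k$ is *moderate* if these elements have height $B^{O(1)}$. Fixed morphisms take moderate points to moderate points. By Cramer's rule, the solution space of a moderate linear system has a moderate basis. We call $f\in GL_p(\mathbb A)$ moderate if $\prod_v\max(1,\|f_v\|,\|f_v^{-1}\|)\le B^{O(1)}$. For a moderate nonzero ideal $\mathfrak a$ and a fixed $c\ge1$,
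$$\prod_{v\mid\mathfrak a}c\ll B^\varepsilon,\qquad\prod_{q_v\le B^{O(1)}}(1+c/q_v)\ll B^\varepsilon.\tag{2.2}$$

**Lemma 2.2.** *Let $X$ be a smooth locally closed subvariety of a projective space over $k_v$, of dimension $n$. Let $L/k_v$ be a finite Galois extension and $u_1,\dots,u_n$ rational functions on $X_L$. Let $X'\subset X(k_v)$ be the set where the $u_i$ are regular and $|u_i|_v\le1$. Then*
$$\int_{X'}|du_1\wedge\dots\wedge du_n|_v\ll1.$$
*Suppose also that $v$ is finite, $L/k_v$ is unramified, and $R\in\mathcal O_L[X_1,\dots,X_n]$ has nonzero reduction. Then the part of $X'$ where $R(u)$ reduces to zero contributes $O(1/q_v)$. The implied constants depend only on $k$, the ambient dimension, and the degrees of $X$, $L$, $u_i$ and $R$.*

*Proof.* Write $u_i=\sum_l\beta_lu_{il}$, where $(\beta_l)$ is an integral basis of $L/k_v$, or $(1,\sqrt{-1})$ for $\mathbb C/\mathbb R$. The $u_{il}$ are rational functions on $X$ of bounded degree, and $|u_{il}|_v\le1$ on $X'$. It suffices to treat each form $du_{1l_1}\wedge\dots\wedge du_{nl_n}$. The associated map sends $X'$ into the unit polydisc. By Bézout's theorem, each fibre has boundedly many non-critical points. The change of variables formula gives the first claim.

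For the second claim, we may assume that the residue characteristic exceeds $\deg R$. At each point in question, there are an iterated partial derivative $R'$ of $R$ (possibly $R$ itself) and an index $i$ with $R'(u)\equiv0$ and $\partial_iR'(u)\not\equiv0$. Replace $u_i$ by $R'(u)/\varpi_v$, where $\varpi_v$ is a uniformizer. This multiplies the integrand by $q_v$, and the first claim applies. ∎

## 3. The linear growth of rational points

There is a universal module $\mathcal E$ on $C\times M$. Indeed, one exists over $\bar k$. Since $H^1(k,\operatorname{Pic}M_{\bar k})=0$, the obstruction comes from $\operatorname{Br}k$, and it vanishes at the point given by our fixed stable module. Distinct points of $M(k)$ give non-isomorphic modules, each with endomorphism ring $k$.

The following observation goes back to Lange [La].

**Lemma 3.1.** *The non-admissible points lie in a proper closed subset of $M$.*

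*Proof.* A submodule with $\chi(F,E/F)<0$ has degree bounded below, and stability bounds its degree above. So these submodules lie in finitely many relative Quot schemes, which are projective over $M$. Suppose that one of them dominates $M$. By generic smoothness, the obstruction map $\operatorname{Ext}^1(E,E)_0\to\operatorname{Ext}^1(F,E/F)$ vanishes at some point of it. This map is surjective because $C$ is a curve. Hence $\chi(F,E/F)\ge0$, a contradiction. ∎

We now fix some auxiliary data. Let $e$ be the index of the generic fibre of $\mathcal A$, and put $b=r/e$. Let $G_0$ be a torsion-free module of rank $e$. It is generically simple. It is also semistable, since its Harder–Narasimhan filtration is defined over $k$. Fix a very ample $\mathcal O_C(1)$, of degree $\delta$, and put
$$G_i=G_0(-i),\qquad G=G_1\oplus\dots\oplus G_b,\qquad P=\mathcal A(m).$$
We take $m$ so large that $\operatorname{Hom}(P,G)=0$, that $(G^\natural)^\vee(m)$ is globally generated, and that $G$ is a subbundle of $G^\sharp=\operatorname{Hom}(G,P\otimes K)^\vee\otimes P\otimes K$.

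Next we replace $\mathcal E$ by $\mathcal E(d)$, with $d$ large. For every geometric fibre $E$ of $\mathcal E$, we may assume that

* $E$ has no nonzero map to $G$, $G\otimes K$, $G^\sharp$ or $G^\sharp/G$;
* $\operatorname{Ext}^1(P,E)$, $H^1(E^\natural(-m))$ and $\operatorname{Ext}^1(G_i,E)$ vanish, for $0\le i\le b$;
* $\operatorname{Hom}(P,E)\otimes P\to E$ is surjective.

Put
$$N=\deg E-\deg G,\qquad n=\dim\operatorname{Hom}(G_0,E).$$
Both tend to infinity with $d$, while $N-n/e$ is independent of $d$. From now on, implied constants may depend on $d$ and $\varepsilon$.

**Lemma 3.2.** *For $d$ large, if $E$ is admissible and $F\subset E$ is saturated of rank $0<r'<r$, then*
$$\dim\operatorname{Hom}(G_0,F)\le\frac{r'}r\,n-e(g-1)\frac{r'(r-r')}r.$$

*Proof.* Put $\mu=\mu(E)-\mu(G_0)$, so that $n=er(\mu+1-g)$. Admissibility gives $\mu(F)\le\mu(E)-(g-1)(r-r')/r$.

If $\mu_{\min}(F)\ge\mu(E)-2rg$, then $\operatorname{Ext}^1(G_0,F)=0$ for large $d$, and Riemann–Roch gives the claim.

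Otherwise, apply the bound $h^0\le\text{rank}\cdot\max(0,\text{slope}+1)$ to the Harder–Narasimhan factors of $(G_0^\natural)^\vee\otimes F^\natural$. For large $d$ it gives
$$\dim\operatorname{Hom}(G_0,F)\le er'(\mu+1)-2erg\le (r'/r)n-erg,$$
which is stronger than the claim. ∎

The sheaf $\mathcal Hom(G,\mathcal E)$ is locally free of rank one over the Azumaya algebra $\mathcal End(G)$. Its reduced norm is a line bundle $\mathcal N\boxtimes\mathcal M$ on $C\times M$, with $\deg\mathcal N=N$. So a map $s:G\to\mathcal E_x$ has a determinant $\det s\in H^0(\mathcal N)\otimes\mathcal M_x$, homogeneous of degree $r$ in $s$. Write
$$h=\log H(x),\qquad\eta=\log H_{\mathcal M}(x).$$
With $\Delta=c_2(\mathcal End\,\mathcal E^\natural)$, we have $\operatorname{ch}(\mathcal E^\natural)=\exp(c_1/r)(r-\Delta/2r+\cdots)$ and $-K_M=\mathrm{pr}_*\Delta$. Grothendieck–Riemann–Roch and (2.1) therefore give
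$$\log\operatorname{vol}\operatorname{Hom}(G_i,\mathcal E_x)=\frac{n+ier\delta}{r}\,\eta-\frac h{2b}+O(1)\qquad(0\le i\le b).\tag{3.1}$$

Let $\mathbb S\to M$ be the total space of the bundle with fibres $\operatorname{Hom}(G,\mathcal E_x)$, and let $\mathbb S^\circ$ be the open set where $\det s\neq0$. On $C\times\mathbb S$ we have the complex $\mathbf T=[G\to\mathcal E]$, in degrees $-1$ and $0$. Over $\mathbb S^\circ$ it is the torsion module $\operatorname{coker}s$. For $G'=G$, $G\otimes K$ or $G^\sharp$, the fibres of $R\operatorname{Hom}(\mathbf T,G')$ have cohomology only in degrees $1$ and $2$. Hence $\operatorname{Ext}^1(\mathbf T,G')$ is a linear scheme over $\mathbb S$ of the kind considered in Lemma 2.1.

A *scale* is a tuple $a=(a_1,\dots,a_b)$ of ideles, each equal to $1$ at the finite places and to one positive real number at all infinite places, with $\log|a_i|=O(\log B)$. It acts on $G$ through the summands. An *$a$-bounded pair* is a point $(x,s)\in\mathbb S^\circ(k)$ such that $H(x)\le B$ and the maps
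$$s_v=s\circ a_v^{-1}$$
are bounded by a fixed constant. The adelic points $(x,s_v)_v$ then lie in a fixed compact subset of $\mathbb S(\mathbb A)$.

For such a pair, put $T=\operatorname{coker}s=\operatorname{coker}s_v$. We define the norm at $v$ of $\xi\in\operatorname{Ext}^1(T,G)$ to be the norm of $a_v\circ\xi$ in the fibre of $\operatorname{Ext}^1(\mathbf T,G)$ at $(x,s_v)$. Put
$$\nu(x,s)=\theta(\operatorname{Ext}^1(T,G)).$$
The class of the extension defined by $s$ is bounded, because it is the value of a tautological section over $\mathbb S$.

The next lemma is the main estimate. Its proof occupies Section 4.

**Lemma 3.3.** *Let $a$ be a scale and $1\le Y\le B^{O(1)}$. Summing over the $a$-bounded pairs with $H_{\mathcal M}(x)\prod_i|a_i|^e\le Y$, we have*
$$\sum_{(x,s)}\frac1{\nu(x,s)}\ll B^\varepsilon\,Y^{2N+r(g-1)+2}.$$

To apply it, we need to bound $\nu$ and to choose a scale. Let $\Lambda_a(x)$ be $\operatorname{Hom}(G,\mathcal E_x)$ with the norms $\|s\circ a_v^{-1}\|_v$. Let $\Phi_a$ be $\operatorname{Hom}(G,G\otimes K)$ with the norms $\|a_v\phi a_v^{-1}\|_v$.

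**Lemma 3.4.** *Every $a$-bounded pair satisfies*
$$\nu(x,s)\ll\frac{\theta(\Phi_a)\,\theta(\Lambda_a(x))}{\operatorname{vol}(\Lambda_a(x))}.$$

*Proof.* Fix $N+1$ sections of $K$ with pairwise disjoint zeros. One of them is invertible on the support of $T$, and it gives a bounded injection $\operatorname{Ext}^1(T,G)\to\operatorname{Ext}^1(T,G\otimes K)$. At every point of $\mathbb S$ there is an exact sequence
$$0\to\operatorname{Hom}(G,G\otimes K)\to\operatorname{Ext}^1(\mathbf T,G\otimes K)\to\operatorname{Ext}^1(E,G\otimes K)=\operatorname{Hom}(G,E)^\vee.$$
By Lemma 2.1 and fact (2), $\nu(x,s)\ll\theta(\Phi_a)\theta(\Lambda_a(x)^\vee)$. Now apply fact (1). ∎

Let $x$ be admissible, and put $E=\mathcal E_x$ and $F_0=0$. For $i=1,\dots,b$, choose $s_i$ of least height in $\operatorname{Hom}(G_0,E)\setminus\operatorname{Hom}(G_0,F_{i-1})$. This set is nonempty by Lemma 3.2. Let $F_i$ be the saturation of $F_{i-1}+s_i(G_0)$. Since $G_0$ is generically simple, $F_i$ has rank $ie$. The numbers $t_i=\log H(s_i)$ satisfy $t_1\le\dots\le t_b$. Put
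$$\tau=\eta+e\sum_it_i,\qquad U=\sum_{i<l}(t_l-t_i)\ge0.$$

**Lemma 3.5.** *We have $\tau\ge-O(1)$ and*
$$\frac ne\,\tau+e^2(g-1)U\le\frac h2+O(1).$$

*Proof.* Fix a nonzero section $\sigma$ of $\mathcal O_C(1)$. The map $s=(\sigma^is_i)_i:G\to E$ is injective. Its determinant has degree $e$ in each $s_i$, so the class of $\det s$ in $\mathbb P(H^0(\mathcal N))$ has height $\ll\exp\tau$. This gives the first claim.

Put $n_i=\dim\operatorname{Hom}(G_0,F_i)$. In any basis of $\operatorname{Hom}(G_0,E)$, at least $n-n_i$ vectors have logarithmic height at least $t_{i+1}$. By fact (3),
$$nt_1+\sum_{i=1}^{b-1}(n-n_i)(t_{i+1}-t_i)\le-\log\operatorname{vol}\operatorname{Hom}(G_0,E)+O(1).$$
Lemma 3.2 gives $b(n-n_i)\ge(b-i)n+e^2(g-1)\,i(b-i)$. Also $U=\sum_ii(b-i)(t_{i+1}-t_i)$. So $b$ times the left side is at least $n\sum_it_i+e^2(g-1)U$. By (3.1), $b$ times the right side is $h/2-(n/e)\eta+O(1)$. ∎

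*Proof of Theorem 1.2.* The first assertion is Lemma 3.1.

For $H(x)\le B$, the numbers $h,\eta,t_1,\dots,t_b$ are $O(\log B)$. We divide the admissible points into $(\log B)^{O(1)}$ classes, on each of which these numbers vary by at most $1$. Fix a class $\mathfrak S$ and a scale with $\log|a_i|=t_i+O(1)$.

Let $x\in\mathfrak S$. The norm-one idele class group is compact, so we may multiply each $s_i$ by an element of $k^\times$ to make $s=(\sigma^is_i)_i$ bounded in $\Lambda_a(x)$. For every $s'$ in the unit ball of $\Lambda_a(x)$, one of $s',s'+s,\dots,s'+rs$ has nonzero determinant. Hence $x$ occurs in $\gg\theta(\Lambda_a(x))$ pairs that are $a$-bounded. Lemma 3.3 with $Y\asymp\exp\tau$, together with Lemma 3.4, gives
$$\#\mathfrak S\ll B^\varepsilon\exp\big((2N+r(g-1)+2)\tau\big)\,\frac{\theta(\Phi_a)}{\operatorname{vol}(\Lambda_a)}.\tag{3.2}$$

We evaluate the last factor. For $i<l$, semistability gives $\operatorname{Hom}(G_i,G_l)=0$. So $\operatorname{Hom}(G_l,G_i\otimes K)$ has dimension $e^2((l-i)\delta+g-1)$, and in $\Phi_a$ its unit ball is dilated by $a_l/a_i$. The remaining summands of $\Phi_a$ contain $O(1)$ bounded vectors. Since $\sum_{i<l}(l-i)(t_l-t_i)=bU/2$, we get
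$$\log\theta(\Phi_a)\le\tfrac12e^2b\delta\,U+e^2(g-1)U+O(1).$$
On the other hand, (3.1) gives
$$\begin{aligned}
\log\operatorname{vol}(\Lambda_a)&=\sum_{i=1}^b(n+ier\delta)\Big(t_i+\frac\eta r\Big)-\frac h2+O(1)\\
&=\Big(\frac ne+\frac{r\delta(b+1)}2\Big)\tau+\tfrac12e^2b\delta\,U-\frac h2+O(1).
\end{aligned}$$
The terms in $\delta U$ cancel in (3.2). As $N-n/e$ is independent of $d$, there is a number $c>0$, independent of $d$, such that
$$\#\mathfrak S\ll B^\varepsilon\exp\Big(\frac h2+\frac ne\,\tau+e^2(g-1)U+c\tau\Big).$$
By Lemma 3.5, this is $\ll B^{1+\varepsilon}\exp(c\tau)\ll B^{1+\varepsilon+ce/2n}$. Taking $d$ large completes the proof. ∎

## 4. Proof of Lemma 3.3

We first attach two adelic structures to each pair.

By the choice of $m$ and $d$, the complex $W=R\operatorname{Hom}(P,\mathbf T)$ is a vector bundle on $\mathbb S$, placed in degree $0$. It fits into an exact sequence
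$$0\to\operatorname{Hom}(P,E)\to W\to\operatorname{Ext}^1(P,G)\to0.$$
Let $p$ be its rank.

Let $\widetilde{\mathbb S}$ be the closure of $\mathbb S^\circ$ in the relative Quot scheme of $\mathcal E$ over $\mathbb S$, where $\mathbb S^\circ$ is embedded by $s\mapsto\operatorname{coker}s$. It is projective over $\mathbb S$, and it carries a flat family $\mathbf T^\flat$ of torsion modules with a map $\mathbf T\to\mathbf T^\flat$. Put $W^\flat=\operatorname{Hom}(P,\mathbf T^\flat)$. The map $W\to W^\flat$ is an isomorphism over $\mathbb S^\circ$.

Let $Q$ be the scheme of torsion modules $T$ with a basis of the $p$-dimensional space $\operatorname{Hom}(P,T)$. It is open in a Quot scheme of $P^{\oplus p}$, and $GL_p$ acts on it.

A *frame* of a normed space is a basis that is bounded and has bounded dual basis. Consider the $a$-bounded pairs whose cokernel is isomorphic to a given module $T$. Represent $T$ by a moderate point $z\in Q(k)$, and identify each cokernel with $T$ by a moderate isomorphism. Frames of $W$ and $W^\flat$ at the points $(x,s_v)$ then give moderate elements
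$$f,\ f^\flat\in GL_p(\mathbb A),$$
and $(f^\flat)^{-1}z$ lies in a fixed compact set $\Omega\subset Q(\mathbb A)$.

We will bound the volume occupied by the $f^\flat$, then the volume occupied by the $f$, and finally the number of pairs that share a given $f$. The Haar measure on $GL_p(\mathbb A)$ is normalized so that each $GL_p(\mathcal O_v)$ has volume one. Let $D\in|\mathcal N|$ be the divisor of $T$, and let $H(D)$ be its height as a point of that projective space.

**Lemma 4.1.** *The set of moderate $f^\flat\in GL_p(\mathbb A)$ with $(f^\flat)^{-1}z\in\Omega$ has image of volume $\ll B^\varepsilon H(D)^{N+r(g-1)}$ in $\operatorname{Aut}(T)(k)\backslash GL_p(\mathbb A)$.*

*Proof.* Choose a Galois extension $k'/k$ of bounded degree by adjoining the points of $D$ to a fixed field over which $\mathcal A$ splits. Order these points and concatenate the socle filtrations of $T^\natural$ at them. This gives a filtration with graded pieces $\mathcal O_{y_i}^{\oplus m_i}$, $1\le i\le\ell$, in which points may repeat. We have
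$$D=\sum m_iy_i,\qquad m_i\le r,\qquad\dim\operatorname{Aut}(T)=\sum m_i^2.$$
The middle inequality holds because $T$ is a quotient of a bundle of rank $r$.

Let $\mathcal F\to C^\ell$ parametrize points of $Q$ with a filtration whose $i$-th graded piece is locally free of rank $m_i$ on the $i$-th point. It is proper over $Q$. The stack $[\mathcal F/GL_p]$ is an iterated stack of extensions over $C^\ell\times\prod BGL_{m_i}$. Hence $\mathcal F\to C^\ell$ is smooth, with irreducible fibres of dimension $p^2-\sum m_i^2$.

Let $\Delta_{il}\subset C^\ell$ be the diagonals. The complex $R\operatorname{Hom}(\mathcal O_{y_l},\mathcal O_{y_i})$ is $[\mathcal O\to\mathcal O(\Delta_{il})]$. So the relative canonical bundle of $\mathcal F$ is, equivariantly, the pullback of
$$\mathcal L=\mathcal O\Big(-\sum_{i<l}m_im_l\Delta_{il}\Big).$$

The chosen filtration is invariant under $\operatorname{Aut}(T)$. It therefore embeds the orbit $O=GL_p\cdot z$ into the fibre $\mathcal F_y$ over $k'$, and the image is open for dimension reasons. Thus $O$ has a nonzero invariant volume form $\omega$, which we may take to be defined over $k$. We regard $\omega$ as an element of $\mathcal L_y$. Let $\|\omega\|_v$ be the least of its norms at the places of $k'$ above $v$. With heights normalized relative to $k$,
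$$\sum_v\log\|\omega\|_v\le\sum_{i<l}m_im_l\,h_\Delta(y_i,y_l)+O(1).$$

The universal divisor over $|\mathcal N|$ has class $\mathcal N\boxtimes\mathcal O(1)$. The norm along it of a line bundle of degree $j$ on $C$ is $\mathcal O(j)$. Functoriality of heights therefore gives
$$\sum_{i,l}m_im_l\,h_\Delta(y_i,y_l)=2N\log H(D)+O(1),\qquad\sum_im_i\,h_K(y_i)=(2g-2)\log H(D)+O(1).$$
We also have $h_\Delta(y_i,y_i)=-h_K(y_i)+O(1)$, $h_K\ge-O(1)$ and $m_i\le r$. It follows that
$$\prod_v\|\omega\|_v\ll H(D)^{N+r(g-1)}.\tag{4.1}$$

Next we estimate $I_v=\int_{O(k_v)\cap\Omega_v}|\omega|_v$. By properness, the domain lifts to a bounded part of $\mathcal F$. Cover this part by finitely many charts with bounded relative étale coordinates $u_j$. In each chart, $|\omega|_v\ll\|\omega\|_v\,|\bigwedge du_j|_v$. Lemma 2.2 gives
$$I_v\ll\|\omega\|_v,$$
uniformly in $v$ and $T$.

There is a sharper bound outside the divisors of a moderate ideal. At such places, $k'/k$ is unramified, $\|\omega\|_v=1$, and $O$ has a smooth homogeneous model that is open in the model of $\mathcal F_y$. The stabilizer is the unit group of an algebra, hence connected. By Lang's theorem, the integral points of the homogeneous model contribute $1+O(1/q_v)$. The other points reduce into a proper closed subset, of bounded degree, of the special fibre of $\mathcal F_y$. They contribute $O(1/q_v)$ by the second part of Lemma 2.2. Thus $I_v\le1+O(1/q_v)$.

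Finally we integrate along the fibres of $f^\flat\mapsto(f^\flat)^{-1}z$. The reductive quotient of $\operatorname{Aut}(T)$ is a product of unit groups of central simple algebras over residue fields $k_j$ of $D$. Use the local factors of $\prod_j\zeta_{k_j}$ as convergence factors. By Weil's computation of Tamagawa numbers [We], the norm-one part of $\operatorname{Aut}(T)(k)\backslash\operatorname{Aut}(T)(\mathbb A)$ has volume $\ll\prod_j\operatorname{Res}_{s=1}\zeta_{k_j}$. By Landau's bound for these residues, this is $(\log B)^{O(1)}$.

Two moderate elements of one fibre differ by a moderate element of $\operatorname{Aut}(T)(\mathbb A)$. The idele norms of its reduced norms lie between $B^{-O(1)}$ and $B^{O(1)}$. So each fibre contributes $(\log B)^{O(1)}$.

When $q_v$ exceeds a suitable power of $B$, we have $f^\flat_v\in GL_p(\mathcal O_v)$, and the local factor, including the convergence factors, is $1+O(q_v^{-2})$. At the other finite places the convergence factors are $1+O(1/q_v)$. The lemma now follows from the bounds for $I_v$, (2.2) and (4.1). ∎

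We now compare $f$ with $f^\flat$. For $z'\in Q(k_v)$ and $\rho\ge1$, define $\Gamma_v(z',\rho)\subset GL_p(k_v)$ as follows. Take a bounded point $(x,s)\in\mathbb S^\circ(k_v)$ with $\|\det s\|_v\ge1/\rho$, a frame of $W^\flat$ that gives $z'$, and a frame of $W$. Then $\Gamma_v(z',\rho)$ is the set of all matrices of $W\to W^\flat$ that arise from such choices.

**Lemma 4.2.** *The volume of $\Gamma_v(z',\rho)$ is $\ll\rho^{2N}$, uniformly in $v$ and $z'$.*

*Proof.* We bound the Jacobian of an orbit map from below and then apply Lemma 2.2.

*Step 1: the orbit map.* Complete the evaluation map to a triangle $F\to W\otimes P\to\mathbf T$. On each fibre, $W\otimes P$ surjects onto $\operatorname{coker}s$. So $F$ is an extension of a submodule of $W\otimes P$ by $\ker s$, and hence is a family of torsion-free modules.

Choose $j$ such that all the $F(j)$ are globally generated and have no $H^1$, and put $p'=h^0(F(j))$. Let $Q'$ be the scheme of modules with these properties, equipped with a basis of $H^0(F(j))$. Let $Z$ be the scheme of quadruples
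$$T\in Q,\qquad F\in Q',\qquad\phi:F\to P^{\oplus p},\qquad\psi:P^{\oplus p}\to T,\qquad\text{with }\psi\phi=0.$$
The group $\mathbf G=GL_p\times GL_{p'}$ acts on $P^{\oplus p}$ and on $Q'$, and it fixes the point of $Q$.

Let $X\to\widetilde{\mathbb S}$ be the variety of bases of $W^\flat$, $W$ and $H^0(F(j))$. It maps to $Z$, and $\psi$ is given by the matrix of $W\to W^\flat$. Over $\mathbb S^\circ$ this matrix is invertible and $F=\ker\psi$. The quadruples with these two properties and a given point of $Q$ form one free $\mathbf G$-orbit.

Embed $Z$ in a projective space $\mathbb P$. Let $J$ be the top exterior power of the infinitesimal action $\operatorname{Lie}\mathbf G\to T_{\mathbb P}|_Z$. We claim that on compact subsets of $X(\mathbb A)$,
$$\|\det s\|_v^{2N}\le C_v\|J\|_v.\tag{4.2}$$
Assume this. Lemma 2.2, applied to the affine coordinates of the orbit map, shows that the relevant subset of $\mathbf G(k_v)$ has volume $\ll\rho^{2N}$. The frames of $H^0(F(j))$ fill a set of volume $\gg1$, so the lemma follows.

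To prove (4.2), it suffices to show that the $2N$-th power of the ideal of $\det s$ lies in the integral closure of the ideal of $J$. The equations of integral dependence then give (4.2) at every place, with $C_v=1$ at almost all places. By the valuative criterion, we may work on an arc $\operatorname{Spec}R\to X$, where $R=\bar k[[\pi]]$, whose generic point lies over $\mathbb S^\circ$. We must show that
$$\operatorname{ord}_\pi J\le2Nc,\qquad\text{where }c=\operatorname{ord}_\pi(\det s).$$

*Step 2: deformations.* On $C_R$ the map $s$ is injective. Hence $\mathbf T=\operatorname{coker}s=\operatorname{coker}\phi$ is a sheaf, and $\operatorname{Hom}(P,\mathbf T)=R^p$. Let $V\subset\mathbf T$ be its $\pi$-power torsion, so that $\mathbf T^\flat=\mathbf T/V$.

Let $\mathfrak g=\operatorname{Lie}\mathbf G\otimes R$. Let $\mathfrak g'\subset\mathfrak g[1/\pi]$ be the lattice of elements that act by an integral tangent vector. Then $\operatorname{ord}_\pi J$ is the length of $\mathfrak g'/\mathfrak g$.

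An element $(\alpha,\alpha')\in\mathfrak g'$ deforms $(F,\phi,\psi)$ over the dual numbers $R[\epsilon]$ and keeps $\mathbf T^\flat$ constant. The cokernel $\widetilde{\mathbf T}$ of the deformed $\phi$ is an extension of $\mathbf T$ by $\mathbf T$, with a map to $\mathbf T^\flat[\epsilon]$. The kernel of the $\epsilon$-component of this map is an extension of $\mathbf T$ by $V$. This defines an $R$-linear map
$$\mathfrak g'\to\operatorname{Ext}^1(\mathbf T,V).$$

We show that its kernel lies in $\mathfrak g$. If the extension splits, then $\widetilde{\mathbf T}\cong\mathbf T[\epsilon]$, compatibly with the maps to $\mathbf T^\flat[\epsilon]$. Since $\operatorname{Hom}(P,\mathbf T)=R^p$, the surjection $P^{\oplus p}[\epsilon]\to\mathbf T[\epsilon]$ differs from the constant one by an element of $\mathfrak{gl}_p(R)$. Composing with the map to $\mathbf T^\flat[\epsilon]$ shows that this element is $\pm\alpha$. So $\alpha$ is integral, and we may subtract it. The deformed $F$ is then the kernel of the constant surjection. Only its basis is deformed, so $\alpha'$ is integral too. Hence
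$$\operatorname{ord}_\pi J\le\operatorname{length}\operatorname{Ext}^1(\mathbf T,V).$$

*Step 3: the length.* We pass to ordinary sheaves and omit $\natural$. A subscript $0$ now denotes restriction to the special fibre. The sheaf $V$ has multiplicity $c$ along that fibre. The resolution $0\to G\to E\to\mathbf T\to0$ and Riemann–Roch give
$$\sum_i(-1)^i\operatorname{length}\operatorname{Ext}^i(\mathbf T,V)=-Nc.\tag{4.3}$$
The layers $V[\pi^{i+1}]/V[\pi^i]$ embed in $V[\pi]\cong\ker s_0\subset G$. There is no nonzero map from $E_0$ to $G$, so $\operatorname{Hom}(\mathbf T,V)=0$.

Put $S=\operatorname{coker}(E^\vee\to G^\vee)$. Since $H^1$ is right exact on $C_R$,
$$\operatorname{Ext}^2(\mathbf T,V)=H^1(S\otimes V).$$
The sheaf $V$ is killed by a power of $\pi$, and it is a quotient of the vector bundle $E'=\ker(E\to\mathbf T^\flat)$. Therefore
$$\operatorname{length}\operatorname{Ext}^2(\mathbf T,V)\le\sum_{i\ge0}h^1(S^{(i)}\otimes E'_0),\qquad S^{(i)}=\pi^iS/\pi^{i+1}S.$$

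The ranks $r_i$ of the sheaves $S^{(i)}$ add up to $c$. Each $S^{(i)}$ is a quotient of $G^\vee$, so it receives a map from $\mathcal O(-m)^{\oplus r_i}$ with torsion cokernel. By flatness of $\mathbf T^\flat$, the bundle $E'_0$ has colength $N$ in $E_0$. As $H^1(E_0(-m))=0$, this gives
$$h^1(S^{(i)}\otimes E_0')\le r_i\,h^1(E'_0(-m))\le r_iN.$$
So $\operatorname{Ext}^2(\mathbf T,V)$ has length at most $Nc$. By (4.3), $\operatorname{Ext}^1(\mathbf T,V)$ has length at most $2Nc$. This proves (4.2). ∎

*Proof of Lemma 3.3.* Fix $T$, and consider the pairs in the sum whose cokernel is isomorphic to $T$. For such a pair, put $\rho_v=\|\det s_v\|_v^{-1}$. These numbers are bounded below by a constant, and
$$\prod_v\rho_v\asymp\frac{H_{\mathcal M}(x)\prod_i|a_i|^e}{H(D)}\le\frac Y{H(D)}.$$
In particular $H(D)\ll Y$. Round each $\rho_v$ up to a nonnegative power of $q_v$, or of $2$ if $v$ is infinite. There are $\ll B^\varepsilon Y$ possible families $(\rho_v)$. Outside a fixed finite set of places, $\Gamma_v(z',1)\subset GL_p(\mathcal O_v)$.

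Let $\mathcal U\subset GL_p(\mathbb A)$ be a fixed compact neighbourhood of $1$. Let $\mathcal G$ be the image in $\operatorname{Aut}(T)(k)\backslash GL_p(\mathbb A)$ of the union of the sets $f\mathcal U$. After enlarging the constants, every element of $f\mathcal U$ or $f^\flat\mathcal U$ still consists of frames. Thus, for $f_1\in f\mathcal U$, every $f_2\in f^\flat\mathcal U$ satisfies
$$f_2^{-1}f_1\in\prod_v\Gamma_v(f_{2,v}^{-1}z,\rho_v).$$
Fubini's theorem, Lemmas 4.1 and 4.2, and (2.2) now give
$$\operatorname{vol}(\mathcal G)\ll B^\varepsilon\,Y\Big(\frac Y{H(D)}\Big)^{2N}H(D)^{N+r(g-1)}.\tag{4.4}$$

It remains to bound the overlaps. The map
$$\operatorname{Ext}^1(\mathbf T,G)\to\operatorname{Ext}^1(\mathbf T,G^\sharp)=\operatorname{Hom}(G,P\otimes K)^\vee\otimes W^\vee$$
is injective on every fibre, because $\operatorname{Hom}(E,G^\sharp/G)=0$. By Lemma 2.1, the norms on $\operat'name{Ext}^1(T,G)$ are determined up to a constant by $a$ and $f$.

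Suppose that $\gamma f'\mathcal U$ meets $f\mathcal U$, where $f'$ belongs to a pair $(x',s')$ and $\gamma\in\operatorname{Aut}(T)(k)$. Then the extension class of $(x',s')$, transported by $\gamma$, is bounded for the norms attached to $(x,s)$. There are $\ll\nu(x,s)$ such classes.

Each class determines $x'$, and it determines $s'$ up to a scalar $\lambda\in k^\times$. Given $s'$, it also determines $\gamma$, since $\mathcal E_{x'}$ has only scalar automorphisms. If $s'$ and $\lambda s'$ are both bounded, then $|\lambda|_v^r\le C_v\|\det s'_v\|_v^{-1}$ for all $v$. This leaves $\ll Y$ values of $\lambda$.

So each point of $f\mathcal U$ lies in $\ll Y\nu(x,s)$ of the sets $\gamma f'\mathcal U$. Give the set attached to each pair the weight $1/\nu(x,s)$ and integrate over $\mathcal G$. We obtain
$$\sum_{\operatorname{coker}s\,\cong\,T}\frac1{\nu(x,s)}\ll Y\operatorname{vol}(\mathcal G).$$

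By the Noether–Deuring theorem, $T$ is determined by its isomorphism class over $\bar k$. Hence each $D$ comes from boundedly many $T$. The projective space $|\mathcal N|$ has dimension $N-g$, so $\sum_DH(D)^{-N}$ converges. Summing (4.4) over the divisors with $H(D)\ll Y$ proves the lemma. ∎

## References

[BM] V. V. Batyrev and Yu. I. Manin, *Sur le nombre des points rationnels de hauteur borné des variétés algébriques*, Math. Ann. 286 (1990).

[BV] E. Bombieri and J. Vaaler, *On Siegel's lemma*, Invent. Math. 73 (1983).

[Bo] J.-B. Bost, *Semi-stability and heights of cycles*, Invent. Math. 118 (1994).

[BL] T. D. Browning and D. Loughran, *Varieties with too many rational points*, arXiv:1311.5755.

[CGLLZ] H.-L. Chang, S. Guo, J. Li, W.-P. Li and Y. Zhou, *A boundedness theorem for principal bundles on curves*, preprint, 2023.

[CH] M. Cornalba and J. Harris, *Divisor classes associated to families of stable varieties, with applications to the moduli space of curves*, Ann. Sci. École Norm. Sup. 21 (1988).

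[GS] H. Gillet and C. Soulé, *On the number of lattice points in convex symmetric bodies and their duals*, Israel J. Math. 74 (1991); erratum, 171 (2009).

[La] H. Lange, *Zur Klassifikation von Regelmannigfaltigkeiten*, Math. Ann. 262 (1983).

[LRV] J. Li, S. L. Rydin Myerson and P. Vishe, *A two-dimensional delta symbol method and its application to pairs of quadratic forms*, arXiv:2411.11355.

[Li] M. Lieblich, *Moduli of twisted sheaves*, Duke Math. J. 138 (2007).

[Ne] P. E. Newstead, *Stable bundles of rank 2 and odd degree over a curve of genus 2*, Topology 7 (1968).

[Oe] J. Oesterlé, *Réduction modulo $p^n$ des sous-ensembles analytiques fermés de $\mathbb Z_p^N$*, Invent. Math. 66 (1982).

[Ra] S. Ramanan, *The moduli spaces of vector bundles over an algebraic curve*, Math. Ann. 200 (1973).

[Sa] P. Salberger, *Counting rational points on projective varieties*, Proc. London Math. Soc. 126 (2023).

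[Ta] S. Tanimoto, *On upper bounds of Manin type*, Algebra Number Theory 14 (2020).

[We] A. Weil, *Adeles and algebraic groups*, Progr. Math. 23, Birkhäuser, 1982.
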